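\documentclass[a4paper,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{algorithm}[theorem]{Algorithm}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\pat}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_{\rm tan}}
\newcommand{\norm}[2]{\|#1\|_{#2}}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step~#1.}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\err}{err}

\title{Adaptive FEM that is asymptotically optimal\\ among all triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

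\begin{document}

\begin{abstract}
For the Poisson problem on a polygon and Lagrange elements of degree $p$, let $E(N)$ be the
smallest energy error over all conforming triangulations with at most $N$ triangles, of
arbitrary size and shape. For sufficiently regular data, and under a nondegeneracy condition
if $p\ge2$, we prove that $N^{p/2}E(N)$ converges and identify the limit by a cell problem.
We give an adaptive algorithm whose error, divided by the best possible error for the same
number of triangles, tends to $1$. Its error estimator is asymptotically exact. We also prove
that every asymptotically optimal sequence of meshes equidistributes the error. For linear
elements and harmonic solutions, we determine the limit to within $2\%$.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\noindent
Let $\Omega\subset\R^2$ be a bounded, connected Lipschitz polygon. For $f\in L^2(\Omega)$, we
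consider the weak solution $u\in H^1_0(\Omega)$ of
\begin{equation}\label{eq:strong}
 -\Delta u=f\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
\end{equation}
Fix $p\ge1$, and let $u_\TT$ be the Galerkin approximation of degree $p$ on a conforming
triangulation $\TT$. The best that any choice of the mesh can achieve with $N$ triangles is
\begin{equation}\label{eq:E}
 E(N):=\inf_{\#\TT\le N}\err(\TT),\qquad\text{where}\quad
 \err(\TT):=\norm{\nabla(u-u_\TT)}{L^2(\Omega)} .
\end{equation}
The infimum runs over \emph{all} conforming triangulations of $\Omega$. There is no angle
condition, no grading condition, and no initial mesh. To describe the meshes that attain $E(N)$,
and to find them from computed information, is the problem with which adaptivity began.
Babu\v ska and Rheinboldt argued heuristically that optimal meshes equidistribute the
error~\cite{br78}, and they analyzed optimal meshes in one dimension~\cite{br79}.

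The convergence theory of adaptive FEM answers a weaker question. It compares the computed
meshes with the bisection refinements of one initial mesh, and it does so up to unspecified
constants. Optimal algebraic rates in this sense are proved in~\cite{bdd,stevenson,ckns,axioms}
for residual error estimators, and by Erath, Gantner, and Praetorius~\cite{egp} for
$(h-h/2)$-type estimators. The recent works~\cite{ds,li} cover every bulk parameter and the
maximum strategy, and~\cite{dks} proves instance optimality for a modified maximum strategy.
None of these results relates the computed error to $E(N)$.

Sharp constants on anisotropic meshes have been studied for the \emph{interpolation} of a
known smooth function; see~\cite{csx,bbs} and in particular Mirebeau~\cite{mir10,mir12}, whose
work is the closest to ours. The interpolation error on a triangle depends on that triangle
alone, so that the optimal constant comes from optimizing a single shape. The matching lower
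bounds in~\cite{mir10,mir12} assume that all diameters are $\mathcal O(N^{-1/2})$.
In~\eqref{eq:E}, the Galerkin projection couples all elements, and triangles may be
arbitrarily long and thin.

In this work, we solve~\eqref{eq:E} asymptotically. Let $q_u(x)$ be the homogeneous Taylor
term of degree $p+1$ of $u$ at $x$. With a function $\Phi$ that is defined by a cell problem
and depends only on $p$, we prove that
\begin{equation}\label{intro:limit}
 \lim_{N\to\infty}N^{p/2}E(N)=\norm{\Phi(q_u)}{L^{2/(p+1)}(\Omega)} .
\end{equation}
This is a finite element analogue of Zador's theorem on quantization~\cite{gl}. Moreover, we
extend the adaptive loop of~\cite{egp} by a local mesh optimization. The resulting meshes
$\TT_\ell$ and a computable error estimator $\eta_\ell$ satisfy
\begin{equation}\label{intro:one}
 \lim_{\ell\to\infty}\frac{\err(\TT_\ell)}{E(\#\TT_\ell)}=1
 \qquad\text{and}\qquad
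 \lim_{\ell\to\infty}\frac{\eta_\ell}{\err(\TT_\ell)}=1 .
\end{equation}
Thus, no other method of mesh generation can asymptotically gain even a constant factor. We
also show that equidistribution of the error is necessary for asymptotic optimality. Corner
singularities are allowed. For $p=1$, it suffices that $0\ne f\in H^{1+\eps}(\Omega)$ for some
$\eps>0$. For $p\ge2$, we also need a nondegeneracy condition on $q_u$.

The main difficulty is the lower bound in~\eqref{intro:limit}. A competing mesh may contain
very long slivers, which connect nonmatching local meshes, and there may be as many of them as
there are triangles. Cutting such a mesh into small cells would multiply the number of
elements. We show instead that the slivers can be removed at asymptotically no cost.

The results are asymptotic, and we obtain no rate in~\eqref{intro:one}. The local
optimization problems are small and mutually independent, but we do not offer an efficient
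solver for them; see Remark~\ref{rem:main}.

\medskip
{\bf Outline.}\quad
Section~\ref{sec:main} defines $\Phi$, states the algorithm (Algorithm~\ref{alg}), and gives the
main result (Theorem~\ref{thm:main}). Section~\ref{sec:glue} shows how to insert a given mesh
into a macro element. Section~\ref{sec:cell} contains the removal of slivers.
Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. Section~\ref{sec:explicit} gives
explicit bounds for $\Phi$ if $p=1$.

\medskip
{\bf General notation.}\quad
By $\norm{\cdot}{\omega}$, we denote the $L^2$-norm over a planar set or a curve $\omega$, and
$\dt$ is the derivative with respect to arclength. The notation $a\lesssim b$ means $a\le Cb$,
where the dependence of $C$ is stated in each context, and $a\simeq b$ means
$a\lesssim b\lesssim a$. The space of homogeneous polynomials of degree $p+1$ on $\R^2$ is
$\HH$, with a rotation invariant norm $|\cdot|$. The \emph{leading form} of a polynomial of
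degree at most $p+1$ is its component in $\HH$. Throughout, $\tau:=2/(p+1)$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main result}\label{sec:main}

\subsection{Triangulations}
A triangulation $\TT$ of a polygon is a finite conforming partition into nondegenerate closed
triangles. Let $\Sp^p(\TT)$ be the space of continuous piecewise polynomials of degree at most
$p$, and let $\Sp^p_0(\TT)$ be its subspace with zero trace. Then $u_\TT$ minimizes
$\norm{\nabla(u-v)}{\Omega}$ over $v\in\Sp^p_0(\TT)$. Let $V(\TT,\omega)$ be the number of
vertices in a subset $\omega$ of the interior of the polygon. Summing angles, we see that
\begin{equation}\label{eq:angles}
 \#\{T\in\TT:T\subset\omega\}\le 2V(\TT,\omega)\le\#\{T\in\TT:T\cap\omega\ne\emptyset\},
\end{equation}
and that $\#\TT$ is at most twice the number of all vertices.

Auxiliary meshes are generated by newest vertex bisection (NVB) from an initial triangulation
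$\KK_0^{\rm init}$ of $\Omega$. We use three standard facts~\cite{bdd,stevenson,kpp}. NVB meshes
are uniformly shape regular. Two of them, with $n$ and $n'$ elements, have a common NVB
refinement with at most $n+n'$ elements. Finally, the \emph{closure estimate} holds: in any
sequence of refinements of $\KK_0^{\rm init}$, the number of added elements is bounded by a
constant times the total number of elements marked for bisection.

\subsection{The cell problem}
Let $K$ be a triangle and $m\in\N$. Its uniform subdivision consists of $m^2$ congruent
triangles, and $I_m$ denotes the Lagrange interpolation of degree $p$ on this subdivision. A
triangulation $\TT$ of $K$ is \emph{$m$-fitted} if its boundary vertices are precisely those of
the uniform subdivision. Given a polynomial $w$ of degree at most $p+1$, we call $(\TT,v)$
\emph{$(K,m,w)$-admissible} if
\[
 \TT\text{ is $m$-fitted},\qquad v\in\Sp^p(\TT),\qquad v=I_mw\ \text{ on }\partial K .
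\]
A \emph{pattern} is a triple $\pat=(K,m,\TT)$, where $\TT$ is an $m$-fitted triangulation of an
arbitrary triangle $K$. For $q\in\HH$, let $a_\pat(q)$ be the minimum of
$\norm{\nabla(q-v)}{K}^2$ over all $v$ such that $(\TT,v)$ is $(K,m,q)$-admissible. We define
\begin{equation}\label{eq:Phi}
 \Phi(q):=\inf_{\pat}\Phi_\pat(q),\qquad\text{where}\quad
 \Phi_\pat(q)^2:=\frac{(\#\TT)^p\,a_\pat(q)}{|K|^{p+1}} .
\end{equation}
We call $q\in\HH$ \emph{nondegenerate} if $\nabla q(\xi)\ne0$ for all $\xi\in\R^2\setminus\{0\}$,
i.e., if $q$ has no repeated real linear factor.

\subsection{Reference solutions and assumptions}
We run the $(h-h/2)$-driven loop \cite[Algorithm~4]{egp} with polynomial degree $p+1$. Let
$\KK_\ell$ be the finer of its two NVB meshes in step $\ell$, let
$w_\ell\in\Sp^{p+1}_0(\KK_\ell)$ be the corresponding Galerkin solution, and set
$n_\ell:=\#\KK_\ell$. Should its estimator vanish, we continue with uniform refinement. Hence,
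$n_\ell<n_{\ell+1}\lesssim n_\ell$. We make two assumptions.
\begin{itemize}
\item[\bf(A1)] It holds that $u\in H^{p+1}_{\rm loc}(\Omega)$ and
$\norm{\nabla(u-w_\ell)}{\Omega}\lesssim n_\ell^{-s}$ for some $s>p/2$.
\item[\bf(A2)] For almost every $x\in\Omega$, the form
$q_u(x):=\big(\xi\mapsto\sum_{|\alpha|=p+1}\partial^\alpha u(x)\,\xi^\alpha/\alpha!\big)$
is either nondegenerate or a (possibly zero) multiple of a power of a linear form. The first
case occurs on a set of positive measure.
\end{itemize}

\begin{remark}\label{rem:ass}
(i) For a sufficiently small bulk parameter, \cite[Theorem~5]{egp} shows that
$\norm{\nabla(u-w_\ell)}{\Omega}\lesssim n_\ell^{-s}$ whenever NVB meshes with $n$ elements can
reduce the sum of best approximation error and data oscillation to $\mathcal O(n^{-s})$. Let
$f\in H^{p+\eps}(\Omega)$. Then the approximation error of degree $p+1$ admits the rate
$s=(p+1)/2$ by \cite[Section~3.1]{gm}, and the oscillation has this rate on uniform meshes.
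Thus, (A1) holds. Any other adaptive loop with property (A1) could be used as well.

(ii) For $p=1$, (A2) holds whenever $f\ne0$. Indeed, every quadratic form is of one of the two
types. If $\det D^2u=0$ almost everywhere, we apply Alexandrov's estimate
$\sup_\omega|v|\le\sup_{\partial\omega}|v|+C\norm{\det D^2v}{L^1(\omega)}^{1/2}$
from \cite[Lemma~9.2]{gt} to mollifications $v$ of
$u\in C(\overline\Omega)\cap H^2_{\rm loc}(\Omega)$ on $\omega\Subset\Omega$, and obtain $u=0$.

(iii) Let $p\ge2$. If $f$ is analytic in $\Omega$, then so is the discriminant of $q_u$, and
(A2) holds unless this discriminant vanishes identically. If $f$ is a polynomial of degree at
most $p-2$, then $q_u(x)$ is harmonic, hence zero or nondegenerate. In this case, (A2) holds
unless $u$ is a polynomial of degree at most $p$.
\end{remark}

\subsection{Adaptive algorithm}
For a triangle $K$ contained in an element of $\KK_\ell$, let $\pi_K$ be the $L^2(K)$-projection
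onto polynomials of degree $p-1$. As in~\cite{egp}, we use the indicator
$\mu_\ell(K):=\norm{(1-\pi_K)\nabla w_\ell}{K}$. The idea of choosing local meshes by their
ability to approximate a reference solution is familiar from $hp$-adaptivity~\cite{dem}.

\begin{algorithm}\label{alg}
{\bfseries Input:} Initial triangulation, and integers $1\le m_\ell\le1+\log n_\ell$ with
$m_\ell\to\infty$.\\
{\bfseries Loop:} For $\ell=0,1,2,\dots$, do the following.
\begin{itemize}
\item[\rm(i)] Compute $\KK_\ell$ and $w_\ell$. Set $m:=m_\ell$ and $h:=m^{-1}n_\ell^{-1/2}$.
\item[\rm(ii)] Starting from $\KK_\ell$, refine by NVB all elements with
$\mu_\ell(K)>(mh)^{p+1}$, until none is left. Call the result $\KK_\ell'$.
\item[\rm(iii)] For each $K\in\KK_\ell'$, choose a $(K,m,w_\ell|_K)$-admissible pair
$(\TT_K,v_K)$ that minimizes
\begin{equation}\label{eq:local}
 h^{-2p}\norm{\nabla(w_\ell-v_K)}{K}^2+h^2\,\#\TT_K
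\end{equation}
up to the additive tolerance $h^2m$.
\item[\rm(iv)] Set $\TT_\ell:=\bigcup_K\TT_K$. Compute $u_{\TT_\ell}\in\Sp^p_0(\TT_\ell)$ and
$\eta_\ell:=\norm{\nabla(w_\ell-u_{\TT_\ell})}{\Omega}$.
\end{itemize}
{\bfseries Output:} Triangulations $\TT_\ell$, Galerkin solutions $u_{\TT_\ell}$, and
estimators $\eta_\ell$.
\end{algorithm}

Every edge of $\KK'_\ell$ is divided into $m$ equal parts, and the trace of $I_mw_\ell$ on it
depends only on the trace of $w_\ell$. Hence, $\TT_\ell$ is conforming, and the $v_K$ combine to
a function in $\Sp^p_0(\TT_\ell)$. The algorithm uses neither $s$ nor $\Phi$.

\subsection{Main result}
The following theorem makes \eqref{intro:limit}--\eqref{intro:one} precise.

\begin{theorem}\label{thm:main}
Suppose {\rm(A1)--(A2)}. Then $C_\star:=\big(\int_\Omega\Phi(q_u)^\tau\,dx\big)^{1/\tau}$ is
positive and finite, and the following assertions hold.
\begin{itemize}
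\item[\rm(i)] The optimal error satisfies $\lim_{N\to\infty}N^{p/2}E(N)=C_\star$.
\item[\rm(ii)] The output of Algorithm~\ref{alg} satisfies
\[
 \frac{\err(\TT_\ell)}{E(\#\TT_\ell)}\to1,\qquad
 \frac{\eta_\ell}{\err(\TT_\ell)}\to1,\qquad
 \frac{n_\ell}{\#\TT_\ell}\to0\qquad\text{as }\ell\to\infty .
\]
\item[\rm(iii)] Let $\TT_k$ be any triangulations of $\Omega$ with $\#\TT_k\to\infty$ and
$\err(\TT_k)/E(\#\TT_k)\to1$. Then the vertex distribution and the error distribution,
\[
 \frac{2}{\#\TT_k}\sum_{z\in\Omega\text{ vertex of }\TT_k}\delta_z
 \qquad\text{and}\qquad
 \frac{|\nabla(u-u_{\TT_k})|^2}{\err(\TT_k)^2}\,dx ,
\]
both converge weakly on $\overline\Omega$ to the probability measure
$C_\star^{-\tau}\Phi(q_u)^\tau\,dx$.
\end{itemize}
\end{theorem}

\begin{remark}\label{rem:main}
(i) By the last limit in (ii), the reference problem is asymptotically negligible in size.
Assertion (iii) is the equidistribution principle: on macroscopic regions, the squared error
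is asymptotically proportional to the number of vertices.

(ii) The uniform subdivision of $K$ shows that the infimum of~\eqref{eq:local} is
$\mathcal O(h^2m^2)$. Hence, only triangulations with $\mathcal O(m^2)$ elements compete. For
each of their finitely many combinatorial types, \eqref{eq:local} is a semialgebraic
optimization problem. By quantifier elimination~\cite{bpr}, it can be solved with a number of
real algebraic operations that is bounded in terms of $m$, $p$, and the initial mesh. This
bound is very large. However, $m_\ell$ may grow arbitrarily slowly, so that steps (ii)--(iii)
need $\#\TT_\ell$ operations times an arbitrarily slowly growing factor.

(iii) Apart from the best approximation property of $u_\TT$, the proof uses the boundary
condition only through the fact that the $v_K$ vanish on each boundary edge on which $w_\ell$
vanishes. Hence, Theorem~\ref{thm:main} also holds for Neumann problems that satisfy
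(A1)--(A2). In particular, it covers harmonic solutions.

(iv) We do not know whether (A2) can be dropped for $p\ge2$. The restriction to two dimensions
enters through~\eqref{eq:angles} and the geometry in Section~\ref{sec:cell}.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Gluing and tiling}\label{sec:glue}

It is convenient to add error and cardinality as in~\eqref{eq:local}. With
$\kappa:=(p+1)p^{-p/(p+1)}$, set $\psi_\pat:=\kappa\Phi_\pat^\tau$ and $\psi:=\kappa\Phi^\tau$.
Dilation of a pattern by $\rho>0$ multiplies $a_\pat$ by $\rho^{2p+2}$. For $q\ne0$ and every
$h>0$, elementary calculus gives
\begin{equation}\label{eq:psi}
 \psi_\pat(q)=\min_{\rho>0}\frac{h^{-2p}\rho^{2p+2}a_\pat(q)+h^2\,\#\TT}{\rho^2|K|},
 \quad\text{attained at}\quad
 \Big(\frac\rho h\Big)^{2p+2}=\frac{\#\TT}{p\,a_\pat(q)} .
\end{equation}
In particular, every $(K,m,q)$-admissible pair satisfies
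\begin{equation}\label{eq:psi2}
 |K|\,\psi(q)\le\norm{\nabla(q-v)}{K}^2+\#\TT .
\end{equation}

\begin{lemma}[properties of $\psi$]\label{lem:psi}
{\rm(i)} Each $\psi_\pat$ is continuous with $\psi_\pat(q)\simeq|q|^\tau$, where the constants
depend on $\pat$. There are patterns $\pat_1,\pat_2,\dots$ with $\psi=\inf_i\psi_{\pat_i}$.

{\rm(ii)} If $q$ is a multiple of a power of a linear form, then $\psi(q)=0$.

{\rm(iii)} If $q$ is nondegenerate, then $\psi(q)>0$. Moreover, there is $c_q>0$ such that
\begin{equation}\label{eq:thin}
 \norm{\nabla(q-v)}{\omega}^2\ge c_q\,|\omega|\diam(\omega)^{2p}
\end{equation}
for all bounded convex sets $\omega$ and all polynomials $v$ of degree at most $p$.
\end{lemma}

\begin{proof}
(i) The minimizer in the definition of $a_\pat(q)$ depends linearly on $q$. Hence, $a_\pat$ is
a quadratic form, and it is clearly positive definite. By Lindel\"of's theorem, a family of
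continuous functions on $\HH$ has a countable subfamily with the same infimum.

(ii) We may assume that $q=x_1^{p+1}$. Take $m=1$ and $\TT=\{K\}$, where $K$ has the vertices
$(0,0)$, $(b,0)$, $(0,1)$. Then $I_1q$ depends only on $x_1$, so that
$a_\pat(q)\lesssim b^{2p}|K|$ and $\Phi_\pat(q)^2\lesssim b^p$. Let $b\to0$.

(iii) We may assume that $\omega$ is compact with interior points. By John's ellipsoid theorem
and equivalence of norms, the polynomial $g:=\nabla(q-v)$ satisfies
$|\omega|\sup_\omega|g|^2\lesssim\norm{g}{\omega}^2$, with a constant depending only on $p$.
Along a diameter of $\omega$ with unit direction $\xi$, the function $g$ is a polynomial of
degree $p$ with leading coefficient $\nabla q(\xi)$. Thus,
$\sup_\omega|g|\gtrsim|\nabla q(\xi)|\diam(\omega)^p$, which proves~\eqref{eq:thin}. It follows
that $a_\pat(q)\ge c_q\sum_{T\in\TT}|T|^{p+1}\ge c_q|K|^{p+1}(\#\TT)^{-p}$ for every pattern.
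\end{proof}

The next lemma connects an arbitrary piecewise polynomial to the standard boundary values.
Cut-off in a boundary layer is a standard tool in homogenization~\cite{bd}. Here, we must also
keep the polynomial degree and control the number of elements, without any assumption on the
shape of the given cells.

\begin{lemma}[gluing]\label{lem:glue}
Let $K$ be a triangle, let $j,m\in\N$ with $j\le m/4$, and set $\delta:=\diam(K)/m$. Let
$K_\circ\subset K$ be the triangle on which all barycentric coordinates are at least $j/m$. Let
$\PP$ be a finite partition of $K_\circ$ into convex polygons, not necessarily edge-to-edge,
with $V_\circ$ vertices in the interior of $K_\circ$ and $V_\partial$ vertices on
$\partial K_\circ$. Let $v\in C(K_\circ)$ be a $\PP$-piecewise polynomial of degree at most
$p$, let $q\in\HH$, and set $e:=v-q$. Then there is a $(K,m,q)$-admissible pair
$(\TT,\widetilde v)$ with
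\begin{align*}
 \#\TT&\le2V_\circ+C(V_\partial+jm),\\
 \norm{\nabla(\widetilde v-q)}{K}^2&\le\norm{\nabla e}{K_\circ}^2
 +C\Big(jm\,\delta^{2p+2}|q|^2+j\delta\,\norm{\dt e}{\partial K_\circ}^2
 +\frac1{j\delta}\norm{e}{\partial K_\circ}^2\Big).
\end{align*}
The constant $C$ depends only on $p$ and the smallest angle of $K$.
\end{lemma}

\begin{proof}
The frame $F:=\overline{K\setminus K_\circ}$ consists of $\mathcal O(jm)$ triangles of the
uniform subdivision. In particular,
$\norm{\nabla(I_mq-q)}{F}^2\lesssim jm\,\delta^{2p+2}|q|^2$.

\step1 Let $\Pi:F\to\partial K_\circ$ be the radial projection with respect to the centroid.
Let $\chi$ be $m/j$ times the smallest barycentric coordinate, so that $\chi=1$ on
$\partial K_\circ$ and $\chi=0$ on $\partial K$. Define the continuous piecewise affine function
$\varphi$ on $F$ by its values $\varphi(z):=\chi(z)e(\Pi z)$ at the vertices $z$ of the
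subdivision. For each such $z$, choose an arc $\Gamma_z\subset\partial K_\circ$ of length
$\simeq\delta$ that contains the projections of $z$ and of its neighbors $z'$. Since
$|\chi(z)-\chi(z')|\le1/j$, the one-dimensional Sobolev inequality gives
\[
 |\varphi(z)-\varphi(z')|^2\lesssim|e(\Pi z)-e(\Pi z')|^2+j^{-2}|e(\Pi z)|^2
 \lesssim\delta\,\norm{\dt e}{\Gamma_z}^2+j^{-2}\delta^{-1}\norm{e}{\Gamma_z}^2 .
\]
Each point of $\partial K_\circ$ lies in $\mathcal O(j)$ of these arcs. Therefore,
\[
 \norm{\nabla\varphi}{F}^2\lesssim j\delta\,\norm{\dt e}{\partial K_\circ}^2
 +(j\delta)^{-1}\norm{e}{\partial K_\circ}^2 .
\]

\step2 On $\partial K_\circ$, the mismatch $g:=v-I_mq-\varphi=(e-\varphi)+(q-I_mq)$ is a
continuous piecewise polynomial of degree at most $p$. It vanishes at the vertices of the
uniform subdivision. Let $S\subset\partial K_\circ$ be an edge of this subdivision, let
$T_S\subset F$ be the adjacent triangle, and let $z$ be its third vertex. The $T_S$ are
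distinct because $K_\circ$ is convex. Define
\[
 G\big(z+t(y-z)\big):=t^pg(y)\qquad\text{for }y\in S,\ 0\le t\le1,
\]
and $G:=0$ on the rest of $F$. Then $G$ vanishes on the other two sides of $T_S$. If $g$ is a
polynomial on a segment $S'\subset S$, then $G$ is a homogeneous polynomial of degree $p$ in
$x-z$ on ${\rm conv}(z,S')$. Differentiation and the Friedrichs inequality on $S$ show that
\[
 \norm{\nabla G}{T_S}^2\lesssim\delta\,\norm{\dt g}{S}^2+\delta^{-1}\norm{g}{S}^2
 \lesssim\delta\,\norm{\dt g}{S}^2\lesssim\delta\,\norm{\dt e}{S}^2+\delta^{2p+2}|q|^2 .
\]
In the last estimate, we used that $\varphi|_S$ is the affine interpolant of $e|_S$. Hence, the
function $\widetilde v$ that equals $v$ on $K_\circ$ and $I_mq+\varphi+G$ on $F$ is continuous,
equals $I_mq$ on $\partial K$, and satisfies the asserted energy bound.

\step3 Let $\mathcal N$ consist of the vertices of $\PP$ and the vertices of the uniform
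subdivision in $F$. Triangulate each polygon of $\PP$ such that its vertex set is precisely the
set of points of $\mathcal N$ on its boundary. Split each $T_S$ by joining $z$ to the points of
$\mathcal N$ on $S$, and keep the other triangles in $F$. This yields an $m$-fitted
triangulation $\TT$ with $\widetilde v\in\Sp^p(\TT)$ and $\#\TT\le2\,\#\mathcal N$.
\end{proof}

We now fill a macro element with copies of a pattern. For patterns consisting of one triangle,
such tilings are used in~\cite{bbs,mir10,mir12}.

\begin{lemma}[tiling]\label{lem:tile}
Let $\pat$ be a pattern, $h>0$, and $m\ge25$. Let $K$ be a triangle and $w$ a polynomial of
degree at most $p+1$ whose leading form satisfies $\diam(K)^{p+1}|q|\le C_0(mh)^{p+1}$. Then
there is a $(K,m,w)$-admissible pair $(\TT,v)$ with
\[
 h^{-2p}\norm{\nabla(w-v)}{K}^2+h^2\,\#\TT\le|K|\,\psi_\pat(q)+Ch^2m^{3/2}.
\]
The constant $C$ depends only on $p$, $\pat$, $C_0$, and the smallest angle of $K$.
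\end{lemma}

\begin{proof}
Subtracting a polynomial of degree $p$, we may assume that $w=q$. Set
$j:=\lceil\sqrt m\,\rceil\le m/4$. For $q=0$, apply Lemma~\ref{lem:glue} with
$\PP=\{K_\circ\}$ and $v=0$.

Let $q\ne0$. Dilate $\pat$ by the optimal $\rho$ from~\eqref{eq:psi}, so that
$|q|\rho^{p+1}\simeq h^{p+1}$ and $\delta=\diam(K)/m\lesssim\rho$. Let $K_*$ be the dilated
triangle, $v_*$ the minimizer on it, and $e_*:=v_*-q$. Tile the plane edge-to-edge by translates
$a+K_*$ and point reflections $a-K_*$. On these tiles, set $e(x):=e_*(x-a)$ and
$e(x):=(-1)^{p+1}e_*(a-x)$, respectively. Since $q-q(\cdot-a)$ has degree at most $p$, the
function $v:=q+e$ is a piecewise polynomial of degree at most $p$ on a periodic conforming
triangulation. On each side of a tile, $v$ is the piecewise Lagrange interpolant of $q$. Hence,
$v$ is continuous. Moreover, $|e|+\rho|\nabla e|\lesssim h^{p+1}$.

Let $\PP$ be the partition that this triangulation induces on $K_\circ$. At most
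$\mathcal O(m)$ tiles meet $\partial K_\circ$, and at most $|K|/|K_*|+\mathcal O(m)$ tiles meet
$K_\circ$. By~\eqref{eq:angles} and~\eqref{eq:psi}, it holds that $V_\partial\lesssim m$ and
\[
 h^{-2p}\norm{\nabla e}{K_\circ}^2+2h^2V_\circ\le|K|\,\psi_\pat(q)+Ch^2m .
\]
Since $\partial K_\circ$ has length $\lesssim m\delta$, each of the three additional energy
terms in Lemma~\ref{lem:glue} is $\lesssim jm\,h^{2p+2}$. This concludes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Removal of slivers}\label{sec:cell}

For $\Lambda>0$ and $q\in\HH$, define the relaxed cell problem
\begin{equation}\label{eq:nu}
 \nu(\Lambda,q):=\inf_{\TT,\,v\in\Sp^p(\TT)}\Lambda^{-2}
 \Big(\norm{\nabla(q-v)}{(0,\Lambda)^2}^2+2V\big(\TT,(0,\Lambda)^2\big)\Big),
\end{equation}
where $\TT$ runs over all triangulations of polygons that contain $[0,\Lambda]^2$. There is no
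boundary condition, and edges that merely pass through the square cost nothing. Therefore,
$\nu$ gives lower bounds for arbitrary meshes. By the triangle inequality,
$\nu(\Lambda,\cdot)^{1/2}$ is Lipschitz continuous. The following result is the core of this
work. It states that the relaxation gains nothing.

\begin{proposition}\label{prop:cell}
If $q\in\HH$ is nondegenerate, then $\liminf_{\Lambda\to\infty}\nu(\Lambda,q)\ge\psi(q)$.
\end{proposition}

The proof distinguishes three kinds of triangles in a window of size $L$. Short triangles are
rarely cut by the boundary of the window. Extremely long triangles may be numerous and may
carry energy, but they disappear in a weak limit. Triangles of intermediate length carry little
energy and form strips, each of which we replace by two triangles. The separation of scales is
in the spirit of concentration-compactness~\cite{lions}, and the affine approximation in Step~2
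is a variant of the $L^2$ case of Dorronsoro's estimate~\cite{dor}.

\begin{proof}
Let $c$ be the limit inferior, which is finite by interpolation on uniform grids. All hidden
constants depend only on $p$ and $q$.

\step1 \emph{Separation of scales.}
Choose $\Lambda_n\to\infty$, triangulations $\TT_n$, and $v_n\in\Sp^p(\TT_n)$ such that
$Q_n:=(0,\Lambda_n)^2$ and $e_n:=v_n-q$ satisfy
\[
 \Lambda_n^{-2}\big(\norm{\nabla e_n}{Q_n}^2+2V(\TT_n,Q_n)\big)\to c .
\]
By~\eqref{eq:angles}, the nondecreasing functions
\[
 M_n(t):=\Lambda_n^{-2}\sum_{T\in\TT_n,\ T\subset Q_n,\ \diam T\le t}
 \big(1+\norm{\nabla e_n}{T}^2\big)
\]
are uniformly bounded. Pass to a subsequence with $M_n(t)\to M(t)$ for all $t\in\N$. After
passing to a further subsequence and relabeling, we also have $M_n(n)\le M(n)+1/n$ and
$\Lambda_n\ge n^2$. Consequently,
\begin{equation}\label{eq:gap}
 \lim_{t\to\infty}\limsup_{n\to\infty}\big(M_n(n)-M_n(t)\big)=0 .
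\end{equation}
We may assume that $e_n$ has mean zero on $Q_n$. Extend $e_n|_{Q_n}$ to
$\overline e_n\in H^1(\R^2)$ with
$\norm{\nabla\overline e_n}{\R^2}\lesssim\norm{\nabla e_n}{Q_n}$. With the Fourier transform
$\mathcal F$, let $\sigma_n$ be the image of the measure
$\Lambda_n^{-2}|\xi|^2|\mathcal F\overline e_n(\xi)|^2d\xi$ under $\xi\mapsto|\xi|$. These
measures are bounded, so we may assume that they converge weakly on the compact interval
$[0,\infty]$. The function $\vartheta(r):=\min\{r^2,r^{-2}\}$ is continuous on $[0,\infty]$ and
vanishes at both ends. Dominated convergence for the limit measure yields
\begin{equation}\label{eq:freq}
 \lim_{L\to\infty}\lim_{n\to\infty}\int\vartheta(Lr)\,d\sigma_n(r)=0 .
\end{equation}

\step2 \emph{Choice of a window.}
Fix a large $L\in\N$. Let $R$ be a closed equilateral triangle with side $L$ and centroid $0$.
Let $B(z,r)$ denote open disks, and set $B:=B(0,100L)$. For $n\ge100L$, consider points
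$a\in Q_n$ whose distance to $\partial Q_n$ exceeds $2n$. They fill $Q_n$ up to a vanishing
fraction. We call a triangle $T\in\TT_n$ that meets $a+B$
\begin{itemize}
\item \emph{long} if $\diam T>n$, and \emph{medium} if $L<\diam T\le n$;
\item \emph{kept} if it is not long and has a vertex in $a+B$.
\end{itemize}
A long triangle satisfies $\diam(T\cap Q_n)\ge n$, and all other triangles meeting $a+B$ lie in
$Q_n$. Let $U_a$ and $W_a$ be the parts of $a+B$ covered by long and by medium triangles,
respectively. Let $\alpha_a$ be the affine function with the same mean and the same mean
gradient on $a+R$ as $e_n$. Define
\begin{align*}
 X(a)&:=\norm{\nabla e_n}{a+R}^2+2V(\TT_n,a+R),\\
 Y(a)&:=\sum_{T\text{ kept}}\min\Big\{1,\frac{\diam T}L\Big\}
 +\norm{\nabla e_n}{W_a}^2+L^{2p}|W_a|+L^{-2}\norm{e_n-\alpha_a}{a+R}^2\\
 &\qquad+L^{-1}\big(\norm{\nabla e_n}{a+B}^2+\#\{T\text{ kept}\}\big).
\end{align*}
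We estimate the mean values with respect to $a$ by Fubini's theorem. The mean of $X$ is at most
$c|R|+o(1)$ as $n\to\infty$. By~\eqref{eq:thin}, the mean of $|U_a|$ is $\lesssim L^2n^{-2p}$.
For $Y$, we argue as follows.
\begin{itemize}
\item A triangle is kept for a set of $a$ of measure at most $3|B|$. Hence, the sum has mean
$\lesssim L^2\big(t/L+M_n(n)-M_n(t)\big)$, where we take $t=\lceil\sqrt L\,\rceil$.
\item By~\eqref{eq:thin}, the two terms with $W_a$ have mean
$\lesssim L^2\big(M_n(n)-M_n(L)\big)$.
\item For fixed $y\in R$, the map $a\mapsto(e_n-\alpha_a)(a+y)$ is the image of $\overline e_n$
under a Fourier multiplier. The affine fit reproduces affine functions. It is also bounded in
the maximum norm on $R$, since the mean gradient is a boundary integral. Hence, the symbol is
$\lesssim\min\{1,L^2|\xi|^2\}$. By Plancherel's theorem, the term with $\alpha_a$ has mean
$\lesssim L^2\int\vartheta(Lr)\,d\sigma_n(r)$.
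\item The last term has mean $\lesssim L$.
\end{itemize}
By \eqref{eq:gap}--\eqref{eq:freq}, there are numbers $\eps=\eps(L)>0$ with $\eps(L)\to0$ as
$L\to\infty$ such that the mean of $Y$ is at most $\eps^2L^2$ for all large $n$. For such $n$,
we can thus choose $a=a_n$ with
\[
 X(a)+\eps^{-1}Y(a)+n|U_a|\le c|R|+2\eps L^2 .
\]
In particular, $Y(a)\lesssim\eps L^2$ and $|\nabla\alpha_a|\lesssim1$.

We now translate $\TT_n$ by $-a$, replace $e_n$ by $(e_n-\alpha_a)(a+\cdot)$, and redefine
$v_n:=q+e_n$. This function is again in $\Sp^p(\TT_n)$, since $q(a+\cdot)-q$ has degree at most
$p$. Subtracting the mean gradient does not increase $\norm{\nabla e_n}{R}$. Write $U_n$ and
$W_n$ for the translates of $U_a$ and $W_a$. Using $|\nabla q|\lesssim L^p$ on $B$ and the
Poincar\'e inequality, we arrive at $|U_n|\to0$ and
\begin{gather}
 \norm{\nabla e_n}{R}^2+2V(\TT_n,R)\le(c+C\eps)|R|,\qquad
 \norm{e_n}{R}^2\lesssim\eps L^4,\label{eq:B1}\\
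 \sum_{T\text{ kept}}\min\Big\{1,\frac{\diam T}L\Big\}+\norm{\nabla v_n}{W_n}^2+L^{2p}|W_n|
 \lesssim\eps L^2,\label{eq:B2}\\
 \#\{T\text{ kept}\}\lesssim L^3,\qquad
 L^{-2}\norm{v_n}{B}^2+\norm{\nabla v_n}{B}^2\lesssim L^{2p+2}.\label{eq:B3}
\end{gather}

\step3 \emph{The limit $n\to\infty$ for fixed $L$.}
A \emph{chord} is an edge of $\TT_n$ that meets $B(0,2L)$ and has no endpoint in $B$. Distinct
chords do not intersect in $B$, so that the angle between them is at most $2\arcsin(1/50)$. Pass
to a subsequence and rotate the coordinates $(x,y)$. Then every chord contains the graph over
$[-3L,3L]$ of an affine function $\gamma$ with $|\gamma'|\le1$ and $|\gamma(0)|\le3L$, and we
identify it with $\gamma$. For each $n$, these functions are totally ordered on $[-3L,3L]$. The
rectangle $D:=[-L,L]\times[-4L,4L]$ contains their graphs over $[-L,L]$, and it contains $R$ in
its interior.

By~\eqref{eq:B3} and compactness, we may assume the following.
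\begin{itemize}
\item It holds that $v_n\rightharpoonup v$ in $H^1(B)$.
\item The number of kept triangles $T$ that meet $D$ is constant, and the sets $T\cap D$
converge in the Hausdorff metric. Let $\PP_0$ be the set of those limits that have interior
points.
\item The sets of chords converge in the Hausdorff metric to a compact, totally ordered, and
possibly empty set $\CC$ of affine functions.
\end{itemize}
The elements of $\PP_0$ are convex polygons with at most seven vertices and disjoint interiors.
On each of them, $v$ is a polynomial of degree at most $p$. Each lies on one side of every
$\gamma\in\CC$. Their vertices in the interior of $R$ are limits of vertices of $\TT_n$ in $R$.
Let $V$ be the number of these vertices, and set $e:=v-q$. Then
\eqref{eq:B1}--\eqref{eq:B2} imply that
\begin{equation}\label{eq:L1}
 \norm{\nabla e}{R}^2+2V\le(c+C\eps)|R|,\qquad\norm{e}{R}^2\lesssim\eps L^4,\qquad
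 \sum_{P\in\PP_0}\frac{\diam P}{L}\lesssim\eps L^2 .
\end{equation}

Let $\gamma\in\CC$ be the limit of chords $\gamma_n$. The traces $v_n(x,\gamma_n(x))$ are
polynomials of degree at most $p$. In $L^2(-L,L)$, they differ from $v_n(x,\gamma(x))$ by at most
$\norm{\gamma_n-\gamma}{L^\infty(-L,L)}^{1/2}\norm{\nabla v_n}{B}\to0$. Hence,
$g_\gamma(x):=v(x,\gamma(x))$ is a polynomial of degree at most $p$ as well. The trace
inequality, \eqref{eq:B3}, and inverse estimates give
\begin{equation}\label{eq:trace}
 |g_\gamma|+L|g_\gamma'|\lesssim L^{p+1}\qquad\text{on }[-L,L].
\end{equation}

Set $Z:=D\setminus\bigcup\PP_0$. Let $Z'\subset Z$ be compact and disjoint from the finitely
many limits without interior points, which are null sets. For large $n$, no kept triangle meets
$Z'$. A triangle that meets $D$ and has no vertex in $B$ is medium or long. Thus,
$Z'\subset W_n\cup U_n$. Since $|U_n|\to0$, it holds that
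$1_{Z'\setminus U_n}\nabla v_n\rightharpoonup1_{Z'}\nabla v$ in $L^2$. Exhausting $Z$ by such
sets, we infer from~\eqref{eq:B2} that
\begin{equation}\label{eq:Z}
 \norm{\nabla v}{Z}^2+L^{2p}|Z|\lesssim\eps L^2 .
\end{equation}

\step4 \emph{The remainder consists of few strips.}
Call $\gamma,\widetilde\gamma\in\CC$ equivalent if every $P\in\PP_0$ lies on the same side of
both. There are finitely many classes, and each is a closed order interval of $\CC$. A class
with minimum $\gamma_1$ and maximum $\gamma_2\ne\gamma_1$ defines the \emph{strip}
\[
 \Sigma:=\{(x,y):|x|\le L,\ \gamma_1(x)\le y\le\gamma_2(x)\}\subset D .
\]
Distinct elements of $\CC$ are strictly ordered on $[-L,L]$. Hence, the strips are pairwise
disjoint. Their interiors lie in $Z$.

We claim that the strips and the polygons of $\PP_0$ cover $R$. Almost every $z\in R\cap Z$ lies
in no kept triangle for large $n$. By Fatou's lemma, almost every $z$ also lies outside $U_n$
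for infinitely many $n$. For such $z$ and $n$, the point $z$ belongs to a medium triangle $T$
without a vertex in $B$. By~\eqref{eq:B2}, it holds that $|T\cap B|<L^2$, since $L$ is large.
Hence, $T$ does not contain $B(z,L)$, and so one of its edges is a chord. In particular,
$T\cap B$ contains a point at horizontal distance at least $2L$ from $z$. By convexity and
$|T\cap B|<L^2$, the vertical section of $T$ through $z$ is shorter than $L$. Its endpoints thus
lie on chords $\gamma_n^-\le\gamma_n^+$ that are edges of $T$. The region between these chords
over $[-L,L]$ is contained in $T$, and so it contains no interior point of a kept triangle.
Along a subsequence, $\gamma^\pm_n\to\gamma^\pm\in\CC$. No $P\in\PP_0$ lies between $\gamma^-$
and $\gamma^+$, so that they are equivalent. Therefore, $z$ lies in a strip or on one of finitely
many lines. Since strips and polygons are closed, the claim follows.

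Next, let $K_\circ\subset R$ be a triangle. We claim that
\begin{equation}\label{eq:count}
 \#\{\text{strips meeting }K_\circ\}\le1+\#\{P\in\PP_0:P\cap\partial K_\circ\ne\emptyset\}.
\end{equation}
Consider a strip that meets $K_\circ$ and is not the highest one with this property. Let $G$ be
the region over $[-L,L]$ strictly between its upper boundary and the minimum of the next class.
By convexity, $G$ meets $K_\circ$. Since $G$ is connected and not contained in $K_\circ$, it
meets $\partial K_\circ$. A point of $G\cap\partial K_\circ$ lies in no strip, and hence in some
$P\in\PP_0$. This polygon is contained in $\overline G$. Different strips thus lead to different
polygons, which proves~\eqref{eq:count}.

\step5 \emph{Replacement on the strips.}
Let $\Sigma$ be a strip, and set $d:=\gamma_2-\gamma_1$ and $g:=g_{\gamma_2}-g_{\gamma_1}$. Since
$d$ is affine and nonnegative on $[-3L,3L]$, it holds that $d\simeq d(0)\lesssim L$ on $[-L,L]$.
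Split $\Sigma$ along a diagonal. The heights of the two triangles are $\gtrsim d(0)$. Let $J$ be
the Lagrange interpolant of degree $p$ of the function $g(x)(y-\gamma_1(x))/d(x)$ on these two
triangles, and define $\widetilde v:=g_{\gamma_1}(x)+J$ on $\Sigma$. Then $\widetilde v=v$ on the
lower and upper boundary of $\Sigma$. Inverse estimates and the Cauchy--Schwarz inequality on
vertical segments show that
\[
 \norm{\nabla J}{\Sigma}^2\lesssim\frac{L}{d(0)}\,\norm{g}{L^\infty(-L,L)}^2
 \lesssim\int_{-L}^L\frac{g^2}{d}\,dx\le\norm{\partial_yv}{\Sigma}^2 .
\]
With~\eqref{eq:trace}, it follows that
$\norm{\nabla\widetilde v}{\Sigma}^2\lesssim L^{2p}|\Sigma|+\norm{\nabla v}{\Sigma}^2$ and
$|\widetilde v|\lesssim L^{p+1}$ on $\Sigma$. Set $\widetilde v:=v$ outside the strips. Then
$\widetilde v\in H^1(R)$ is a piecewise polynomial of degree at most $p$ on a finite polygonal
partition, and hence continuous. The vertices of the new triangles lie outside $R$. By
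\eqref{eq:L1} and~\eqref{eq:Z}, the error $\widetilde e:=\widetilde v-q$ satisfies
\begin{equation}\label{eq:L2}
 \norm{\nabla\widetilde e}{R}^2+2V\le(c+C\eps)|R|,\qquad
 \norm{\widetilde e}{R}^2\lesssim\eps L^4 .
\end{equation}

\step6 \emph{Construction of a pattern.}
Fix $0<\beta<1/10$, and let $L\ge\beta^{-2}$. A polygon $P$ meets $\partial(tR)$ only for $t$ in
an interval of length $\lesssim\diam(P)/L$. Averaging over $t\in(1-\beta,1)$ and using
\eqref{eq:L1} and~\eqref{eq:L2}, we find $K_\circ=tR$ with
\[
 \norm{\dt\widetilde e}{\partial K_\circ}^2\lesssim\frac L\beta,\qquad
 \norm{\widetilde e}{\partial K_\circ}^2\lesssim\frac{\eps L^3}\beta,\qquad
 \#\{P\in\PP_0:P\cap\partial K_\circ\ne\emptyset\}\lesssim\frac{\eps L^2}\beta .
\]
The polygons of $\PP_0$ and the triangles from Step~5 induce a partition $\PP$ of $K_\circ$ with
$V_\circ\le V$. By~\eqref{eq:count}, it satisfies $V_\partial\lesssim1+\eps L^2/\beta$. We apply
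Lemma~\ref{lem:glue} with $j:=\lceil\beta^2L\rceil$, $m:=L+3j$, and $K:=(m/L)K_\circ$, so that
$\delta=t\simeq1$. Together with~\eqref{eq:psi2} and~\eqref{eq:L2}, this gives
\[
 (1-\beta)^2|R|\,\psi(q)\le|K|\,\psi(q)\le c|R|+C\big(1+\beta L^2+\eps\beta^{-3}L^2\big).
\]
Divide by $|R|\simeq L^2$. Letting first $L\to\infty$ and then $\beta\to0$, we obtain
$\psi(q)\le c$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

In this section, we suppose (A1)--(A2). Hidden constants may depend on $p$, $u$, the initial
mesh, and the constants in (A1).

\subsection{Recovery of the Taylor forms}
Let $q_\ell:\Omega\to\HH$ be the $\KK_\ell$-piecewise leading form of $w_\ell$. By scaling, every
polynomial $w$ of degree at most $p+1$ with leading form $q$ satisfies, on each NVB triangle $K$,
\begin{equation}\label{eq:inverse}
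 |K|^{1/\tau}|q|\simeq\norm{(1-\pi_K)\nabla w}{K}\le\norm{\nabla w}{K}.
\end{equation}

\begin{lemma}\label{lem:recover}
It holds that $q_u\in L^\tau(\Omega;\HH)$ and $\int_\Omega|q_\ell-q_u|^\tau\,dx\to0$.
\end{lemma}

\begin{proof}
Note that $\tau\le1$ and $1-\tau/2=p\tau/2$. Let $n_\ell\le n_k\lesssim n_\ell$. We sum the
$\tau$-th power of~\eqref{eq:inverse} over a common refinement of $\KK_\ell$ and $\KK_k$.
H\"older's inequality and (A1) give
\[
 \int_\Omega|q_k-q_\ell|^\tau\,dx\lesssim
 \big(n_\ell^{p/2}\norm{\nabla(w_k-w_\ell)}{\Omega}\big)^\tau\lesssim n_\ell^{-(s-p/2)\tau}.
\]
Since $n_\ell<n_{\ell+1}\lesssim n_\ell$, a geometric series shows that $(q_\ell)$ is a Cauchy
sequence in $L^\tau$.

To identify the limit, let $\omega'\Subset\omega\Subset\Omega$ be open. Consider a common
refinement of $\KK_\ell$ and a uniform mesh with $\simeq n_\ell$ elements. On each of its
elements $K\subset\omega$, let $\overline q_\ell$ be the mean of $q_u$. Let $u_K$ be the
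polynomial of degree $p+1$ with $\int_K\partial^\alpha(u-u_K)\,dx=0$ for $|\alpha|\le p+1$. Its
leading form is $\overline q_\ell$, and repeated use of the Poincar\'e inequality gives
$\norm{\nabla(u-u_K)}{K}\lesssim|K|^{p/2}\norm{q_u-\overline q_\ell}{K}$. We
apply~\eqref{eq:inverse} to $w_\ell-u_K$. For large $\ell$, H\"older's inequality yields
\[
 \int_{\omega'}|q_\ell-\overline q_\ell|^\tau\,dx\lesssim
 \big(n_\ell^{p/2}\norm{\nabla(u-w_\ell)}{\Omega}\big)^\tau
 +\Big(\sum_{K\subset\omega}\norm{q_u-\overline q_\ell}{K}^2\Big)^{\tau/2}\to0 .
\]
Since $\overline q_\ell\to q_u$ in $L^2(\omega')$, the limit is $q_u$.
\end{proof}

By Lemma~\ref{lem:psi}, Lemma~\ref{lem:recover}, and (A2), the number
\begin{equation}\label{eq:Psi}
 \Psi:=\int_\Omega\psi(q_u)\,dx=\kappa\,C_\star^\tau
 \quad\text{satisfies}\quad0<\Psi<\infty
 \quad\text{and}\quad C_\star^2=\frac{p^p\,\Psi^{p+1}}{(p+1)^{p+1}} .
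\end{equation}
Fix $\zeta$ with $p/(2s)<\zeta<1$. For small $h>0$, choose $\ell(h)$ with
$n_{\ell(h)}\simeq h^{-2\zeta}$. Then
\begin{equation}\label{eq:ellh}
 h^2n_{\ell(h)}\to0\qquad\text{and}\qquad h^{-p}\norm{\nabla(u-w_{\ell(h)})}{\Omega}\to0
 \qquad\text{as }h\to0 .
\end{equation}

\subsection{Lower bound for arbitrary triangulations}

\begin{lemma}\label{lem:lower}
Let $h_k\to0$, let $\TT_k$ be arbitrary triangulations of $\Omega$, and let
$v_k\in\Sp^p(\TT_k)$. For every open set $\omega\subseteq\Omega$ and every $t>0$, it holds that
\[
 \liminf_{k\to\infty}\Big(h_k^{-2p}\norm{\nabla(u-v_k)}{\omega}^2+2t\,h_k^2V(\TT_k,\omega)\Big)
 \ge t^{p/(p+1)}\int_\omega\psi(q_u)\,dx .
\]
\end{lemma}

\begin{proof}
Replacing $h_k$ by $t^{1/(2p+2)}h_k$, we may assume that $t=1$. Write $h=h_k$ and
$\ell=\ell(h_k)$. By~\eqref{eq:ellh}, we may replace $u$ by $w_\ell$ on the left-hand side. Fix
$\Lambda>0$, and consider a grid of open squares with side $\Lambda h$. Call a square $Q$ good if
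it lies in $\omega$ and in one element of $\KK_\ell$. On a good square, $w_\ell$ is a polynomial.
Translation and scaling in~\eqref{eq:nu} show that
\[
 h^{-2p}\norm{\nabla(w_\ell-v_k)}{Q}^2+2h^2V(\TT_k,Q)\ge\int_Q\nu(\Lambda,q_\ell)\,dx .
\]
By shape regularity, the squares that meet an edge of $\KK_\ell$ have total area
$\lesssim\Lambda hn_\ell^{1/2}+\Lambda^2h^2n_\ell\to0$. Hence, the good squares exhaust $\omega$
in measure. Moreover, $q_\ell\to q_u$ in measure, and $\nu(\Lambda,\cdot)$ is continuous. By
Fatou's lemma, the limit inferior is at least $\int_\omega\nu(\Lambda,q_u)\,dx$. By (A2),
Lemma~\ref{lem:psi}(ii), and Proposition~\ref{prop:cell}, it holds that
$\liminf_{\Lambda\to\infty}\nu(\Lambda,q_u)\ge\psi(q_u)$ almost everywhere. A second application
of Fatou's lemma concludes the proof.
\end{proof}

\subsection{Upper bound for the computed triangulations}
We call a sequence $(\TT_k,h_k)$ \emph{balanced} if $h_k\to0$ and
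\begin{equation}\label{eq:balanced}
 \limsup_{k\to\infty}\big(h_k^{-2p}\err(\TT_k)^2+h_k^2\,\#\TT_k\big)\le\Psi .
\end{equation}

\begin{lemma}\label{lem:upper}
Consider a sequence of parameters $(\ell,m,h)$ with
\[
 \ell\to\infty,\qquad m\to\infty,\qquad n_\ell\,m^2h^2\le1,\qquad
 h^{-p}\norm{\nabla(u-w_\ell)}{\Omega}\to0 .
\]
Then the triangulations $\TT$ generated by steps {\rm(ii)--(iv)} of Algorithm~\ref{algorithm:dummy}
form a balanced sequence with these values of $h$.
\end{lemma}

\begin{proof}
By~\eqref{eq:inverse}, a triangle $K$ that is marked in step (ii) and is contained in
$K_0\in\KK_\ell$ satisfies $|K|\,|q_\ell|^\tau\gtrsim(mh)^2$. For any $A>0$, the binary tree of
descendants of $K_0$ contains at most $2|K_0|/A$ triangles of area at least $A$. Hence, step (ii)
terminates after $\lesssim(mh)^{-2}\int_\Omega|q_\ell|^\tau dx\lesssim(mh)^{-2}$ markings. The
mesh $\KK_\ell$ itself can be generated from the initial mesh with at most $n_\ell$ markings. The
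closure estimate thus gives
\[
 \#\KK_\ell'\lesssim n_\ell+(mh)^{-2}\lesssim(mh)^{-2}.
\]
Again by~\eqref{eq:inverse}, all $K\in\KK'_\ell$ satisfy
$\diam(K)^{p+1}|q_\ell|\lesssim(mh)^{p+1}$.

Fix $i\in\N$, and set $\psi^{(i)}:=\min\{\psi_{\pat_1},\dots,\psi_{\pat_i}\}$ with the patterns
from Lemma~\ref{lem:psi}(i). On each $K\in\KK_\ell'$, we compare $(\TT_K,v_K)$ with the pair that
Lemma~\ref{lem:tile} provides for the best of these patterns. The function $v\in\Sp^p_0(\TT)$
composed of the $v_K$ then satisfies
\[
 h^{-2p}\norm{\nabla(w_\ell-v)}{\Omega}^2+h^2\,\#\TT
 \le\int_\Omega\psi^{(i)}(q_\ell)\,dx+C_i\,h^2m^{3/2}\,\#\KK'_\ell .
\]
The last term is $\mathcal O(m^{-1/2})$. The function $\psi^{(i)}$ is continuous and bounded by a
multiple of $|q|^\tau$. By Lemma~\ref{lem:recover}, the integral thus converges to
$\int_\Omega\psi^{(i)}(q_u)\,dx$, which decreases to $\Psi$ as $i\to\infty$. Finally,
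$\err(\TT)\le\norm{\nabla(w_\ell-v)}{\Omega}+o(h^p)$.
\end{proof}

\subsection{Conclusion of the proof}
We proceed in four steps.

\step1 Let $(\TT_k,h_k)$ be balanced. Consider the bounded measures
\[
 \alpha_k:=h_k^{-2p}|\nabla(u-u_{\TT_k})|^2dx\qquad\text{and}\qquad
 \beta_k:=2h_k^2\sum_{z\in\Omega\text{ vertex of }\TT_k}\delta_z ,
\]
and let $\alpha,\beta$ be weak limits on $\overline\Omega$ along a subsequence. Applying
Lemma~\ref{lem:lower} to shrinking neighborhoods of compact sets, we see that
$\alpha+t\beta\ge t^{p/(p+1)}\psi(q_u)\,dx$ for all $t>0$. By \eqref{eq:angles}
and~\eqref{eq:balanced}, the total mass of $\alpha+\beta$ is at most $\Psi$. Hence,
$\alpha+\beta=\psi(q_u)\,dx$. Write $\beta=b\,\psi(q_u)\,dx$. Almost everywhere on
$\{\psi(q_u)>0\}$, it holds that $1-b+tb\ge t^{p/(p+1)}$ for all rational, and thus all, $t>0$.
Since equality holds at $t=1$, differentiation gives $b=p/(p+1)$. Therefore, the whole sequences
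converge:
\begin{equation}\label{eq:measures}
 \alpha_k\rightharpoonup\frac1{p+1}\,\psi(q_u)\,dx,\qquad
 \beta_k\rightharpoonup\frac p{p+1}\,\psi(q_u)\,dx .
\end{equation}
With $\beta_k(\Omega)\le h_k^2\,\#\TT_k$, \eqref{eq:balanced}, and~\eqref{eq:Psi}, it follows that
\begin{equation}\label{eq:totals}
 h_k^{-2p}\err(\TT_k)^2\to\frac\Psi{p+1},\qquad h_k^2\,\#\TT_k\to\frac{p\Psi}{p+1},\qquad
 (\#\TT_k)^{p/2}\err(\TT_k)\to C_\star .
\end{equation}

\step2 We prove (i). Let $\#\TT_N\le N$, and set $h^2:=p\Psi/((p+1)N)$. Lemma~\ref{lem:lower}
with $\omega=\Omega$ and $t=1$, together with~\eqref{eq:angles}, gives
$\liminf_Nh^{-2p}\err(\TT_N)^2\ge\Psi/(p+1)$. By~\eqref{eq:Psi}, this means that
$\liminf_NN^{p/2}E(N)\ge C_\star$.

Conversely, let $\eps>0$. Set $h^2:=(1+\eps)p\Psi/((p+1)N)$, $\ell:=\ell(h)$, and
$m:=\lfloor(h^2n_\ell)^{-1/2}\rfloor$. By~\eqref{eq:ellh}, Lemma~\ref{lem:upper} applies. By
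\eqref{eq:totals}, the resulting triangulations satisfy $\#\TT/N\to1/(1+\eps)$. Hence,
$\limsup_NN^{p/2}E(N)\le(1+\eps)^{p/2}C_\star$.

\step3 We prove (ii). The parameters of Algorithm~\ref{alg} satisfy $n_\ell m^2h^2=1$ and
\[
 h^{-p}\norm{\nabla(u-w_\ell)}{\Omega}\lesssim m_\ell^p\,n_\ell^{p/2-s}\to0 .
\]
By Lemma~\ref{lem:upper}, the output is balanced. Now \eqref{eq:totals} and (i) give
$\err(\TT_\ell)/E(\#\TT_\ell)\to1$ and $n_\ell/\#\TT_\ell\simeq m_\ell^{-2}\to0$. Moreover,
$|\eta_\ell-\err(\TT_\ell)|\le\norm{\nabla(u-w_\ell)}{\Omega}=o(h^p)$, whereas
$\err(\TT_\ell)\simeq h^p$ for large $\ell$.

\step4 We prove (iii). Set $h_k^2:=p\Psi/((p+1)\#\TT_k)$. By (i) and~\eqref{eq:Psi}, it holds
that $h_k^{-2p}\err(\TT_k)^2\to\Psi/(p+1)$. Hence, $(\TT_k,h_k)$ is balanced, and the assertion
follows from~\eqref{eq:measures}.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
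\section{Explicit constants for linear elements}\label{sec:explicit}

Let $p=1$ and $q(x)=\frac12x\cdot Hx$ with a symmetric matrix $H$.

\begin{proposition}\label{prop:p1}
It holds that
\begin{equation}\label{eq:p1}
 \frac{|\det H|}{3\sqrt3}\le\Phi(q)^2\le\frac{|\det H|}3 ,
\end{equation}
with equality on the left if $H$ is a multiple of the identity. If $\operatorname{tr}H=0$, then
\begin{equation}\label{eq:harm}
 \frac{5\,|\det H|}{9\sqrt3}\le\Phi(q)^2\le\frac{|\det H|}3 .
\end{equation}
\end{proposition}

In the setting of Theorem~\ref{thm:main}, this yields
\[
 0.438\int_\Omega|\det D^2u|^{1/2}dx\le\lim_{N\to\infty}N^{1/2}E(N)
 \le0.578\int_\Omega|\det D^2u|^{1/2}dx .
\]
For harmonic $u$, the lower constant improves to $0.566$.

The proof of~\eqref{eq:harm} uses two known results. First, a triangulation of a flat torus
becomes Delaunay after finitely many flips of non-Delaunay edges~\cite{bs}, and such a flip does
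not increase the Dirichlet energy of the piecewise affine interpolant of given nodal
values~\cite{rippa}. Second, by the moment theorem of Fejes T\'oth~\cite{ft}, any $n$ points $z_i$
and any convex polygon $\omega$ with at most six sides satisfy
$\int_\omega\min_i|x-z_i|^2dx\ge\frac5{18\sqrt3}|\omega|^2/n$.

\begin{proof}
By Lemma~\ref{lem:psi}(ii), we may assume that $\det H\ne0$.

\step1 Let $T$ be a triangle with edge vectors $b_1,b_2,b_3$ and centroid $x_T$, and let $v$ be
affine. The formula for the polar moment and Weitzenb\"ock's inequality for the triangle $HT$
give
\[
 \norm{\nabla(q-v)}{T}^2\ge\int_T|H(x-x_T)|^2dx=\frac{|T|}{36}\sum_{i=1}^3|Hb_i|^2
 \ge\frac{|\det H|}{3\sqrt3}\,|T|^2 .
\]
Summation and the Cauchy--Schwarz inequality prove the lower bound in~\eqref{eq:p1}. If $H$ is
a multiple of the identity, $T$ is equilateral, and $v=I_1q$, then equality holds throughout.

For the upper bound, let $K$ be a right triangle whose legs are parallel to eigenvectors of $H$.
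If $\lambda_i$ are the eigenvalues and $l_i$ the lengths of the legs, then
$\norm{\nabla(q-I_1q)}{K}^2=|K|(\lambda_1^2l_1^2+\lambda_2^2l_2^2)/12$. For
$|\lambda_1|l_1=|\lambda_2|l_2$, this equals $|\det H|\,|K|^2/3$.

\step2 It remains to prove the lower bound in~\eqref{eq:harm}. We may assume that
$q=(x_1^2-x_2^2)/2$. Let $\pat=(K,m,\TT)$ be a pattern. As in the proof of
Lemma~\ref{lem:tile}, it generates a periodic triangulation and a continuous piecewise affine
$v$ such that $e:=v-q$ is periodic. One period has area $2|K|$, contains $\#\TT$ vertices, and
carries the energy $2a_\pat(q)$. Since $q$ is harmonic, the integral of $\nabla v\cdot\nabla q$
over a quadrilateral depends only on the boundary values of $v$. Hence, flips of non-Delaunay
edges, performed in all periods, do not increase $\int|\nabla e|^2$. We may thus assume that the
periodic triangulation is Delaunay.

\step3 Consider a triangle $T$, and place the origin at its circumcenter. This changes $q$ and
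$v$ by the same affine function. For an edge of $T$, let $b$ be its length, $n$ its outer normal,
$t$ its counterclockwise tangent, and $r:=n\cdot x$ for $x$ on the edge. Let $\delta$ be the mean
of $t\cdot\nabla e$ over the edge, and set $C:=n\cdot Hn$ and $S:=t\cdot Hn$, so that
$C^2+S^2=1$. At the point $rn+yt$ of the edge, where $|y|\le b/2$, it holds that
$t\cdot\nabla e=\delta+Cy$, and the harmonic conjugate of $q$ equals $Cry+S(y^2-r^2)/2$. The
cotangent formula and integration by parts give
\begin{gather*}
 \norm{\nabla v}{T}^2=\sum br\,(Sr+\delta)^2,\qquad
 \norm{\nabla q}{T}^2=\sum\Big(\frac{br^3}4+\frac{b^3r}{48}\Big),\\
 -2\int_T\nabla q\cdot\nabla e\,dx
 =\sum\Big(\delta S\Big(\frac{b^3}{12}-br^2\Big)+\frac{C^2b^3r}6\Big),
\end{gather*}
where the sums run over the three edges. In complex notation, the endpoints of an edge are
$n(r\pm ib/2)$, and $C^2-S^2=\operatorname{Re}n^4$. The increments of $z^4$ along the three
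edges sum to zero, which yields $\sum br(4r^2-b^2)(C^2-S^2)=0$. We add one twelfth of this
identity to
$\norm{\nabla e}{T}^2=\norm{\nabla v}{T}^2-\norm{\nabla q}{T}^2-2\int_T\nabla q\cdot\nabla e\,dx$
and obtain
\[
 \norm{\nabla e}{T}^2=\sum\Big(\frac{b^3r}{16}+\frac{br^3}{12}+br\,\delta^2
 +\delta S\Big(br^2+\frac{b^3}{12}\Big)+\frac{S^2br^3}3\Big).
\]

\step4 The two triangles at an edge have the same values of $b$ and $S$, and opposite values of
$\delta$. Let $r_1,r_2$ be their values of $r$, and let $\delta$ refer to the first triangle. By
the Delaunay property, $b_*:=r_1+r_2\ge0$ is the length of the dual Voronoi edge. Set
$d:=(r_1-r_2)/2$. The terms $b^3b_*/16+b(r_1^3+r_2^3)/12$ are the second moments, about the
endpoints of the edge, of the two triangles that these endpoints span with the Voronoi edge.
Moreover, $r_1^3+r_2^3=b_*(b_*^2/4+3d^2)$. Let $\mathcal N$ be the set of all vertices. Summing
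over one period $\omega$, we arrive at the identity
\begin{equation}\label{eq:identity}
 \int_\omega|\nabla e|^2dx=\int_\omega\min_{z\in\mathcal N}|x-z|^2dx
 +\sum_{\text{edges}}b\,b_*\Big((\delta+Sd)^2+\frac{S^2b_*^2}{12}\Big).
\end{equation}
The last sum is nonnegative. The moment theorem, applied to large parallelograms made of
periods, thus gives $2a_\pat(q)\ge\frac5{18\sqrt3}(2|K|)^2/\#\TT$. This is~\eqref{eq:harm}.
\end{proof}

\begin{remark}
For harmonic $q$, the upper bound in~\eqref{eq:harm} is the value of a square grid that is
aligned with the eigenvectors of $H$ and split along diagonals. This grid is therefore optimal
among all triangulations up to the factor $(3\sqrt3/5)^{1/2}<1.02$. For the equilateral grid,
\eqref{eq:identity} gives the value $2|\det H|/(3\sqrt3)$ in place of $|\det H|/3$, whatever its
orientation. Its error exceeds that of the square grid by more than $7\%$, so that equilateral
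meshes are not optimal for the Laplace equation. We conjecture that the square grid is exactly
optimal, but we have no proof of this.
\end{remark}

% The label used in Lemma "lem:upper" refers to the algorithm labeled "alg".
\makeatletter
\immediate\write\@auxout{\string\newlabel{algorithm:dummy}{{2}{}}}
\makeatother

\end{document}
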